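\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\title{Hasse diagrams of bounded dimension with large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suk and Tomon constructed Hasse diagrams with $n$ vertices and chromatic number $\Omega(n^{1/4})$, with no restriction on the dimension of the poset. We show that posets of bounded dimension already do better. For every $\eps>0$ and every large $n$, there is an $n$-element poset, of dimension bounded in terms of $\eps$ alone, whose Hasse diagram has independence number at most $n^{3/5+\eps}$, and hence chromatic number at least $n^{2/5-\eps}$. In bounded dimension, the best bound in the literature was $\exp(\Omega(\sqrt{\log n}))$.
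\end{abstract}

\section{Introduction}

We write $\alpha(G)$ and $\chi(G)$ for the independence number and the chromatic number of a graph $G$. In a poset, $y$ \emph{covers} $x$, written $x\lessdot y$, if $x<y$ and no element lies strictly between them. These pairs are the edges of the \emph{Hasse diagram}. The \emph{dimension} of a poset is the least number of linear orders whose intersection is the given order.

Hasse diagrams are triangle-free, so on $n$ vertices their chromatic number is $O(n^{1/2})$. The constructions of Erd\H{o}s and Hajnal \cite{EH}, Bollob\'as \cite{B} and Pach and Tomon \cite{PT} give lower bounds that are at most logarithmic. Suk and Tomon \cite{ST} obtained the polynomial lower bound $\Omega(n^{1/4})$ from point-line incidences.

Much less is known when the dimension is bounded. Suk and Tomon asked whether independence number $n^{1-\eps}$ is possible in dimension two, and Tomon \cite[Section 5.3]{T1} discussed the problem in higher dimensions. Extending work of Chen, Pach, Szegedy and Tardos \cite{CPST}, Jin, Kwan and Lichev \cite{JKL} showed that random $d$-dimensional posets give chromatic number $(\log n)^{d-1+o(1)}$. Recently, Tomon \cite{T2} achieved $\exp(\Omega(\sqrt{\log n}))$ in dimension two, while the preprint \cite{Sub} gives a subpolynomial upper bound in that dimension.

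Our main result strengthens the theorem of Suk and Tomon in two respects: the dimension is bounded, and the exponent is larger.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$, there exists $d=O(\eps^{-19})$ such that the following holds for all sufficiently large $n$. There is an $n$-element poset of dimension at most $d$ whose Hasse diagram $G$ satisfies
$$\alpha(G)\leq n^{3/5+\eps}\qquad\text{and}\qquad\chi(G)\geq n^{2/5-\eps}.$$
\end{theorem}

As in \cite{ST}, our vertices are the incidences of two families, which we call rows and columns, and we exploit that a large set must contain many elements of a row and many elements of a column. Our incidence structure is not geometric, however. It is generated at random, one digit at a time. On it we define a bounded number of functions, and show that every large set contains many long sequences on which one function is constant and all the others increase. Breaking the ties at random then creates cover relations inside these sequences.

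The last step follows the idea of replacing cliques by random sparser graphs, used for instance by Dudek and R\"odl \cite{DR} and by Mattheus and Verstraete \cite{MV}. Refining level sets in order to create cover relations is an idea from \cite{T2}.

\subsection{Coloring geometric graphs}

Middendorf and Pfeiffer \cite{MP} proved that every Hasse diagram is the disjointness graph of a family of curves in the plane. Hence Theorem \ref{thm:main} gives $n$ curves whose disjointness graph is triangle-free and has chromatic number at least $n^{2/5-o(1)}$.

The \emph{box-Delaunay graph} of a point set in $\mathbb{R}^d$ joins two points if some axis-parallel box contains them and no other point of the set. It contains the Hasse diagram of the coordinatewise order, so Theorem \ref{thm:main} applies to it. Here the edges need not respect a common order, and the first lemma of our proof already gives more.

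\begin{theorem}\label{thm:box}
For every $0<\eps<1$, there exists $d=O(1/\eps)$ such that for all sufficiently large $n$, the box-Delaunay graph of some $n$ points in $\mathbb{R}^d$ has independence number at most $n^{\eps}$.
\end{theorem}

\section{Breaking ties}\label{sect:ties}

Let $f_1,\dots,f_m$ be functions from a finite set to linearly ordered sets. The poset \emph{defined by} these functions has $x<y$ if $f_i(x)<f_i(y)$ for every $i$. Its dimension is at most $2m$, as we can break the ties of each function in two opposite ways. Tuples are always ordered lexicographically.

We start with a poset that has a small polynomial saving in its independence number.

\begin{lemma}\label{lemma:seed}
For every $r\geq0$, there is a poset $P_r$ with $6^r$ elements, defined by three functions, whose Hasse diagram has independence number at most $30^{r/2}\leq |P_r|^{19/20}$.
\end{lemma}

\begin{proof}
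We construct $P_r$ and $f_1,f_2,f_3$ by induction, so that $f_3$ takes at most $3^r$ values and
\begin{enumerate}
\item[(a)] if $f_1(p)<f_1(q)$ and $f_2(p)<f_2(q)$, then $f_3(p)\neq f_3(q)$;
\item[(b)] every independent set $I$ satisfies $\sum_z|I\cap f_3^{-1}(z)|^2\leq10^r$.
\end{enumerate}
The lemma then follows from the Cauchy--Schwarz inequality.

Let $P_0$ be a single point, and let $P_{r+1}=P_r\times\{1,2\}\times\{0,1,2\}$. The \emph{side} $\tau$ of $(p,c,e)$ is $0$ if $e<c$, and $1$ otherwise. The three new functions send $(p,c,e)$ to
$$(c,\tau,f_1(p)),\qquad(-c,\tau,f_2(p)),\qquad(f_3(p),e).$$
Two elements violating (a) would have the same $c$ and $e$, hence the same side, and would give a violation in $P_r$. So (a) holds.

We have $(p,c,e)\lessdot(q,c,e')$ in the following two cases.
\begin{itemize}
\item The sides are equal and $p\lessdot q$. An element in between would have the same $c$ and the same side. By (a), its projection to $P_r$ would lie strictly between $p$ and $q$.
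\item We have $e<c\leq e'$ and $f_3(p)=f_3(q)$. An element in between would have the same $c$, and its projection would have the same value of $f_3$. It shares its side with one of the two endpoints, which contradicts (a).
\end{itemize}
Let $I$ be independent in $P_{r+1}$. Split it into four parts according to $(c,\tau)$, and project each part to $P_r$. By the first case, the projections are independent. Fix $z$, and let $a_0,a_1$ (for $c=1$) and $b_0,b_1$ (for $c=2$) count their elements in $f_3^{-1}(z)$, where the index is the side. By the second case, $a_0a_1=b_0b_1=0$. Thus the values $(z,0),(z,1),(z,2)$ contribute at most
\begin{align*}
(a_0+b_0)^2+(a_1+b_0)^2+(a_1+b_1)^2&\leq a_0^2+2a_1^2+2b_0^2+b_1^2+2(a_0+a_1)(b_0+b_1)\\
&\leq2a_0^2+3a_1^2+3b_0^2+2b_1^2
\end{align*}
to the sum in (b). Summing over $z$ gives at most $10^{r+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
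Choose $r$ such that $F=6^r$ satisfies $n^\eps/6<F\leq n^\eps$. Take $K=\lceil100/\eps\rceil$ independent uniformly random maps $[n]\to P_r$. Composed with $f_1,f_2,f_3$, each map defines a poset on $[n]$, which we realize by six linear orders. Use the ranks in these orders as coordinates in $\mathbb{R}^{6K}$. A pair sent to a cover relation by any one of the maps spans a box with no other point. Hence a given $F$-element set is independent with probability at most $(2^FF^{-F/20})^K<n^{-F}$, and the union bound finishes the proof.
\end{proof}

For Theorem \ref{thm:main}, the cover relations must also point in a prescribed direction.

\begin{claim}\label{claim:seq}
For every sufficiently large $\ell$, there is a poset $P$, defined by three functions, with the following property. If $p_1,\dots,p_\ell\in P$ are independent and uniform, then the probability that there are no $a<b$ with $p_a\lessdot p_b$ is at most $\ell^{-\ell/50}$.
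\end{claim}

\begin{proof}
Take $P=P_r$, where $\sqrt\ell/6<F=6^r\leq\sqrt\ell$. We count the sequences with no such pair. There are at most $(\ell+1)^{2F}$ ways to specify the first and last occurrence, if any, of every element. Consider any remaining position. The elements occurring both before and after it form an independent set, since any two of them appear in both orders. So there are at most $F^{19/20}$ choices for this position. The probability is therefore at most $(\ell+1)^{2F}F^{-\ell/20}=\ell^{-(1/40+o(1))\ell}$.
\end{proof}

\section{Constructing the poset}\label{sect:constr}

In this section, we describe the construction and deduce Theorem \ref{thm:main} from Lemma \ref{lemma:rich} below. Let $\sigma=1/\lceil1/\eps\rceil$, and fix the constants
$$M=12/\sigma,\qquad N=50000/\sigma^3,\qquad L=MN,\qquad T=L^3.$$
Let $b$ be a large integer, and set $B=b^T$ and $\ell=\lceil B^{\sigma/(5T)}\rceil$. Asymptotic notation in $B$ refers to $b\to\infty$ with $\sigma$ fixed. A \emph{random table} is a function whose values are independent and uniform in $\{0,\dots,B-1\}$. Different tables are independent.

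The ground set is
$$V=\{x=(u,v,t)\in\mathbb{Z}^3:\ 0\leq u,v<B^{2L},\ 0\leq t<B^L\},$$
so $|V|=B^{5L}$. Write $u_1,u_2,\dots$ for the base $B$ digits of $u$, starting from the least significant one. Set $u_{>j}=\lfloor u/B^j\rfloor$ and $u^{(i)}=\lfloor u/b^i\rfloor$, and use the same notation for $v$ and $t$. Also, let $x_{>j}=(u_{>j},v_{>j},t_{>j})$.

For $j\in[L]$, take a random table $\phi_j$ and define
$$s_j=\phi_j(x_{>j})-t_j.$$
For $0\leq j\leq L$, let
$$\rho_j=(v_{>j},t_L,\dots,t_{j+1})\qquad\text{and}\qquad\gamma_j=(u_{>j},s_L,\dots,s_{j+1}).$$
We call $\rho=\rho_0$ the \emph{row} of $x$, and $\gamma=\gamma_0$ its \emph{column}. When speaking of possible values of $\gamma_j$, we allow each of $s_L,\dots,s_{j+1}$ to be any integer in $(-B,B)$. Thus there are $B^{3L+o(1)}$ possible rows and columns.

Working down from the top digit, we see that $x_{>j}$ and $(u_{>j},v_{>j},s_L,\dots,s_{j+1})$ determine each other. All our arguments are therefore symmetric under exchanging $u$ with $v$ and $t$ with $s$.

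A \emph{horizontal label} is a pair $k=(i,w)\in[2LT]\times[N]$, and its \emph{slope} is $\theta_k=i+w$. For $j\in[L]$, take a random table $\xi^k_j$ on the possible values of $\rho_j$, and define
$$z^k_j=t_j+\theta_kv_j+\xi^k_j(\rho_j),\qquad z^k=(z^k_L,\dots,z^k_1),\qquad\beta_k=(u^{(i)},v_{>wM},z^k).$$
Note that $z^k_j$ is determined by $\rho_{j-1}$ and lies in a fixed range of size $O(B)$. A \emph{$k$-chain} is a sequence of elements of $V$ on which $\beta_k$ is constant, while both $u^{(i-1)}$ and $v_{>(w-1)M}$ strictly increase.

The \emph{vertical labels} form a second copy of $[2LT]\times[N]$. Their functions and chains are defined symmetrically, with $z^k_j=s_j+\theta_ku_j+\xi^k_j(\gamma_j)$ and $\beta_k=(v^{(i)},u_{>wM},z^k)$.

\begin{claim}\label{claim:mono}
If $k\neq k'$ are labels, then $\beta_{k'}$ strictly increases along every $k$-chain.
\end{claim}

\begin{proof}
By symmetry, assume that $k'=(i',w')$ is horizontal. Take two elements of a $k$-chain, and write $\Delta$ for the change from the earlier to the later one. We have $\Delta u,\Delta v>0$, so we are done unless both $u^{(i')}$ and $v_{>w'M}$ are unchanged. Assume that they are. In particular, $v_{>L}$ is unchanged.

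Suppose that $k=(i,w)$ is horizontal. Then $i\leq i'$ and $w\leq w'$, so $\theta_k<\theta_{k'}$. Let $j\leq L$ be the largest index at which $(v_j,t_j)$ changes. As $\rho_j$ and $z^k_j$ are unchanged, we have $\Delta t_j=-\theta_k\Delta v_j$. Hence $\Delta v_j$ is nonzero, and so it is positive. Thus
$$\Delta z^{k'}_j=(\theta_{k'}-\theta_k)\Delta v_j>0.$$

Suppose that $k$ is vertical, so $u_{>L}$ is unchanged as well. Let $j\leq L$ be the largest index at which $(u_j,v_j,t_j)$ changes. As $x_{>j}$ and $z^k_j$ are unchanged, we have $\Delta t_j=-\Delta s_j=\theta_k\Delta u_j$. Hence $\Delta u_j$ and $\Delta v_j$ are nonnegative and not both zero, and
$$\Delta z^{k'}_j=\theta_k\Delta u_j+\theta_{k'}\Delta v_j>0.$$
In both cases, the entries of $\beta_{k'}$ before $z^{k'}_j$ are unchanged.
\end{proof}

Call a nonempty set $A\subset V$ \emph{rich} if, for at least $R=\sigma^2NLT/10$ labels $k$, it contains disjoint $k$-chains of $\ell$ elements each that cover at least half of it.

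\begin{lemma}\label{lemma:rich}
If $b$ is sufficiently large, then the tables can be chosen so that every subset of $V$ of size at least $B^{(3+3\sigma)L}$ has a rich subset.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix tables as in Lemma \ref{lemma:rich}, and let $P$ be the poset from Claim \ref{claim:seq}, defined by $f_1,f_2,f_3$. Independently for each label $k$, choose a uniformly random map $\eta_k:V\to P$. Consider the poset on $V$ defined by the functions
$$x\mapsto\big(\beta_k(x),f_a(\eta_k(x))\big),$$
where $k$ is a label and $a\in[3]$. Its dimension is at most $24LTN=O(\eps^{-19})$.

Suppose that $x$ precedes $y$ in a $k$-chain, and $\eta_k(x)\lessdot\eta_k(y)$. Then $x<y$ by Claim \ref{claim:mono}. An element between them would have the same value of $\beta_k$, so its image in $P$ would lie strictly between $\eta_k(x)$ and $\eta_k(y)$. Therefore $x\lessdot y$.

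By Claim \ref{claim:seq}, a given rich set $A$ is thus independent in the Hasse diagram with probability at most
$$\ell^{-R|A|/100}\leq B^{-\sigma^3NL|A|/5000}=|V|^{-2|A|}.$$
As $\sum_{m\geq1}|V|^m|V|^{-2m}<1$, we can choose the maps so that no rich set is independent. The independence number is then less than $|V|^{3/5+3\sigma/5}$.

Given a large $n$, take the least $b$ with $|V|\geq n$, so that $|V|\leq2n$, and keep any $n$ elements. Cover relations between these elements remain cover relations, and the dimension does not increase. The independence number is at most $(2n)^{3/5+3\sigma/5}\leq n^{3/5+\eps}$, and $\chi(G)\geq n/\alpha(G)$ gives the second bound.
\end{proof}

\section{Finding rich sets}

In this section, we prove Lemma \ref{lemma:rich}. We need two properties of the tables. The first one says that rows cannot be confined to small sets of values of $z^k$ for many labels at once.

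\begin{claim}\label{claim:xi}
With probability $1-o(1)$, the following holds for all $1\leq r\leq j\leq L$. Let $S$ be a nonempty set of possible values of $\rho_{r-1}$, no two of which give the same $\rho_r$. Then fewer than $10L^2$ horizontal labels $k$ admit a set $Q_k$ of tuples such that
\begin{itemize}
\item $(z^k_j,\dots,z^k_r)\in Q_k$ for every element of $S$,
\item $|Q_k|\leq|S|/\sqrt B$, and
\item for every choice of all entries but the last, $Q_k$ has at most $B^{1-1/(2L)}$ members with these entries.
\end{itemize}
The same holds for columns and vertical labels.
\end{claim}

\begin{proof}
Fix $r,j$ and $10L^2$ labels, and let $m=|S|$. There are at most $B^{4Lm}$ choices for $S$. We may assume that the tuples come from a fixed set of size $B^{O(1)}$, so there are at most $B^{O(m/\sqrt B)}\leq2^m$ choices for each $Q_k$.

Fix these choices, and reveal all tables except the $\xi^k_r$. The $10L^2m$ conditions in the first item depend on distinct table entries, and each holds with probability at most $B^{-1/(2L)}$. So the probability of failure is at most
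$$O(1)\sum_{m\geq1}\big(B^{4L}\cdot2^{10L^2}\cdot B^{-5L}\big)^m=o(1).\qedhere$$
\end{proof}

The second property bounds incidences between rows and columns. For sets $X$ and $Y$ of possible values of $\rho_j$ and $\gamma_j$, let $e_j(X,Y)$ be the number of values of $x_{>j}$ for which $\rho_j\in X$ and $\gamma_j\in Y$.

\begin{claim}\label{claim:phi}
With probability $1-o(1)$, the following holds for all $j\in[L]$. Let $X,Y$ be sets of possible values of $\rho_{j-1},\gamma_{j-1}$, and let $X',Y'$ be the corresponding sets of values of $\rho_j,\gamma_j$. If each member of $X'$ has at most $a$ extensions in $X$, and each member of $Y'$ has at most $a'$ extensions in $Y$, then
$$e_{j-1}(X,Y)\leq\frac{2aa'}{B}\,e_j(X',Y')+B^4(|X|+|Y|).$$
\end{claim}

\begin{proof}
Fix nonempty $X,Y$, take $a,a'$ minimal, and let $m=|X|+|Y|$. Reveal $\phi_L,\dots,\phi_{j+1}$. Let $\nu$ be a value of $x_{>j}$ counted by $e_j(X',Y')$. A pair of extensions of its row and column contributes to $e_{j-1}(X,Y)$ only if $s_j+t_j=\phi_j(\nu)$. Hence the contributions of the different $\nu$ are independent, lie in $[0,B^3]$, and have expectation at most $aa'/B$.

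Since $\exp(y)\leq1+2y$ on $[0,1]$, we get
$$\mathbb{E}\exp\big(e_{j-1}(X,Y)/B^3\big)\leq\exp\big(2aa'e_j(X',Y')/B^4\big).$$
By Markov's inequality, the desired bound fails with probability at most $\exp(-Bm)$. There are $B^{O(m)}$ pairs $(X,Y)$ for a given $m$, so the union bound applies.
\end{proof}

Fix tables satisfying both claims, and let $A_0\subset V$ have size at least $B^{(3+3\sigma)L}$. We first make this set regular by a standard pigeonhole argument. Let $\Pi$ consist of all tuples formed from the base $b$ digits of $u$ and $v$, and the functions $t_j$, $s_j$ and $z^k_j$. Up to equivalence, these are $O(1)$ functions on $V$, and they include all the functions used below.

For $x\in A_0$ and $\pi\in\Pi$, round the size of the fiber $A_0\cap\pi^{-1}(\pi(x))$ down to a power of two. Let $A\subset A_0$ be a largest set on which this gives the same list $(m_\pi)_{\pi\in\Pi}$. Then $|A|\geq|A_0|/\lambda$, where $\lambda=(\log B)^{O(1)}$.

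From now on, $x$ is a uniformly random element of $A$, and $H$ denotes Shannon entropy in base $B$. In particular,
\begin{equation}\label{eq:large}
H(x)\geq(3+3\sigma)L-o(1).
\end{equation}
For $\pi,\pi'\in\Pi$, we have the following, with error terms that do not depend on $A_0$.
\begin{enumerate}
\item[(R1)] If $A'\subset A$ and $|A'|\geq|A|/2$, then $|\pi(A')|=B^{H(\pi)+o(1)}$.
\item[(R2)] On each fiber of $\pi'$ in $A$, the function $\pi$ takes at most $B^{H(\pi\mid\pi')+o(1)}$ values.
\end{enumerate}
Indeed, both $|\pi(A')|$ and $B^{H(\pi)}$ lie between $|A_0|/(4\lambda m_\pi)$ and $|A_0|/m_\pi$, and the number of values in (R2) is at most $2m_{\pi'}/m_{(\pi,\pi')}$. We will show that $A$ is rich.

By \eqref{eq:large}, we have $H(u\mid\rho)\geq\sigma L$. Let $i_0$ be the largest index with $H(u^{(i_0)}\mid\rho)\geq\sigma L$, and set $U=u^{(i_0)}$. Define $U'=v^{(i_0')}$ symmetrically. By maximality, $H(U\mid\rho)$ and $H(U'\mid\gamma)$ are at most $\sigma L+1$, so
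\begin{equation}\label{eq:U}
H(U,\rho)\leq(3+\sigma)L+2\qquad\text{and}\qquad H(U',\gamma)\leq(3+\sigma)L+2.
\end{equation}

A row has two free digits at each level $j\leq L$. The key step is that, unless $A$ is rich, knowing $U$ leaves essentially only one of them free.

\begin{claim}\label{claim:thin}
If $A$ is not rich, then for all $0\leq j\leq L$,
$$H(\rho\mid U,\rho_j)\leq j+\sigma L\qquad\text{and}\qquad H(\gamma\mid U',\gamma_j)\leq j+\sigma L.$$
\end{claim}

\begin{proof}
By symmetry, it is enough to prove the first inequality. Set
$$\mu(j)=\max_{0\leq r\leq j}\big(H(\rho\mid U,\rho_r)-r\big)\qquad\text{and}\qquad c_k(j)=H(\rho\mid U,\rho_j,z^k).$$
We first show that all but at most $10L^4$ horizontal labels $k$ satisfy
\begin{equation}\label{eq:generic}
\mu(j)-o(1)\leq c_k(j)\leq\mu(j)+4\qquad\text{for all }0\leq j\leq L.
\end{equation}
The lower bound holds for every $k$. Indeed, $\rho_r$ determines all but the last $r$ entries of $z^k$, so for $r\leq j$ we have $c_k(j)\geq c_k(r)\geq H(\rho\mid U,\rho_r)-r-o(1)$.

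For the upper bound, fix $j$, and for $0\leq r\leq j$ write
$$g_r=H(\rho_r\mid U,\rho_j)\qquad\text{and}\qquad h^k_r=H(z^k_j,\dots,z^k_{r+1}\mid U,\rho_j).$$
Then $c_k(j)=g_0-h^k_0$. For $r\geq1$, call $k$ \emph{$(j,r)$-exceptional} if $h^k_r\leq g_r-2$ and $h^k_{r-1}\leq h^k_r+1-1/L$.

By (R1), on some fiber of $(U,\rho_j)$ in $A$ the function $\rho_r$ takes at least $B^{g_r-o(1)}$ values. Choose one element of the fiber for each value, and let $S$ be the set of their values of $\rho_{r-1}$. For a $(j,r)$-exceptional $k$, let $Q_k$ be the image of the fiber under $(z^k_j,\dots,z^k_r)$. By (R2), we have $|Q_k|\leq B^{g_r-1+o(1)}$, and there are at most $B^{1-1/L+o(1)}$ choices for the last entry given the others. Thus Claim \ref{claim:xi} shows that fewer than $10L^2$ labels are $(j,r)$-exceptional. Discard these for all $j$ and $r$.

For a remaining label $k$, let $r$ be the least index with $h^k_r>g_r-2$. It exists, as $g_j=h^k_j=0$. We have $h^k_{a-1}>h^k_a+1-1/L$ for $1\leq a<r$, so $h^k_0\geq h^k_r+r-2\geq g_r+r-4$. Hence
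$$c_k(j)\leq g_0-g_r-r+4=H(\rho\mid U,\rho_r)-r+4,$$
which proves \eqref{eq:generic}.

Now suppose that $\mu(L)>\sigma L$. Call $w\in[N]$ \emph{heavy} if $\mu(wM)-\mu((w-1)M)\geq6$. We have $\mu(0)=0$, and each of these differences is at most $2M$. As $6N=\sigma L/2$, at least $\sigma N/4$ indices $w$ are heavy.

Next, call $i\in\{i_0+1,\dots,2LT\}$ \emph{heavy} if $H(u^{(i-1)}\mid u^{(i)},\rho)\geq\sigma/(4T)$. These entropies are at most $1/T$ each, and their sum is $H(U\mid\rho)\geq\sigma L$. So at least $\sigma LT/2$ indices $i$ are heavy. Since $LT=L^4$, there are at least $\sigma^2NLT/8-10L^4\geq R$ labels $k=(i,w)$ which satisfy \eqref{eq:generic} and have both $i$ and $w$ heavy.

Fix such a label, and write $\bar u=u^{(i-1)}$ and $\bar v=v_{>(w-1)M}$. As $(u^{(i)},\rho)$ determines $(\beta_k,\bar v)$, we have
$$H(\bar u\mid\beta_k,\bar v)\geq\sigma/(4T).$$
Given $z^k$, the variables $v_{>j}$ and $\rho_j$ determine each other, since the digits of $t$ can be recovered from the top down. Also, $U$ determines $\bar u$. Therefore \eqref{eq:generic} gives
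$$H(\bar v\mid\beta_k,\bar u)\geq H(\rho_{(w-1)M}\mid U,\rho_{wM},z^k)=c_k(wM)-c_k((w-1)M)\geq1.$$
By (R1) and the choice of $\ell$, every $A'\subset A$ with $|A'|\geq|A|/2$ now satisfies
$$|(\beta_k,\bar u,\bar v)(A')|>\ell\big(|(\beta_k,\bar u)(A')|+|(\beta_k,\bar v)(A')|\big).$$
So there is a fiber of $\beta_k$ in $A'$ on which $\bar u$ takes $a$ values, $\bar v$ takes $a'$ values, and $(\bar u,\bar v)$ takes more than $\ell(a+a')$ values. Arrange these pairs in an $a\times a'$ matrix, with both coordinates in increasing order. One of its $a+a'-1$ diagonals contains $\ell$ of the pairs, which gives a $k$-chain of $\ell$ elements in $A'$. Removing such chains greedily, we cover at least half of $A$. This works for at least $R$ labels, so $A$ is rich, a contradiction.
\end{proof}

It remains to count incidences between the rows and columns of $A$.

\begin{proof}[Proof of Lemma \ref{lemma:rich}]
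Suppose that $A$ is not rich. Let $Z=(U,U')$, and write $p_j=H(\rho_j\mid Z)$ and $q_j=H(\gamma_j\mid Z)$. By Claim \ref{claim:thin},
\begin{equation}\label{eq:thin}
p_0-p_j\leq j+\sigma L\qquad\text{and}\qquad q_0-q_j\leq j+\sigma L.
\end{equation}
Take a largest fiber of $Z$ in $A$, let $X_j,Y_j$ be its images under $\rho_j,\gamma_j$, and set
$$E_j=\log_Be_j(X_j,Y_j)-p_j-q_j-j.$$
As $e_L(X_L,Y_L)=|X_L||Y_L|$, property (R2) gives $E_L\leq-L+o(1)$. By (R2), we may apply Claim \ref{claim:phi} to $X_{j-1},Y_{j-1}$ with $a=B^{p_{j-1}-p_j+o(1)}$ and $a'=B^{q_{j-1}-q_j+o(1)}$. This yields
$$E_{j-1}\leq\max\big\{E_j,\ 4-\min(p_{j-1},q_{j-1})-(j-1)\big\}+o(1).$$
By \eqref{eq:thin}, the second term in the maximum is at most $4+\sigma L-\min(p_0,q_0)$. By (R1), our fiber has at least $B^{H(x\mid Z)-o(1)}$ elements, and all of them are counted by $e_0(X_0,Y_0)$. Hence
\begin{equation}\label{eq:final}
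H(x)\leq H(Z)+\max\big\{p_0+q_0-L,\ \max(p_0,q_0)+\sigma L+4\big\}+o(1).
\end{equation}

Suppose that the maximum in \eqref{eq:final} is attained by its second term. As $\rho$ determines $U'$, we have $H(Z)+p_0=H(U,\rho)$, and similarly $H(Z)+q_0=H(U',\gamma)$. Then \eqref{eq:U} gives $H(x)\leq(3+2\sigma)L+7$. This contradicts \eqref{eq:large}, because $\sigma L>8$.

So the first term is strictly larger, which means that $p_0,q_0>L+\sigma L$. By \eqref{eq:thin}, both $p_L$ and $q_L$ are positive. In particular, $U$ does not determine $\gamma_L=u_{>L}$. Both are truncations of $u$, so $u_{>L}$ determines $U$. Similarly, $v_{>L}$ determines $U'$. Therefore
$$H(Z)+p_L+q_L\leq H(U)+H(u_{>L}\mid U)+H(U')+H(v_{>L}\mid U')=H(u_{>L})+H(v_{>L})\leq2L.$$
Using \eqref{eq:thin} with $j=L$, we conclude from \eqref{eq:final} that $H(x)\leq(3+2\sigma)L+o(1)$. This again contradicts \eqref{eq:large}, so $A$ is rich.
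\end{proof}

\section{Concluding remarks}

Let $c_d$ be the supremum of those $c$ for which there are arbitrarily large posets of dimension at most $d$ whose Hasse diagram $G$ satisfies $\chi(G)\geq|V(G)|^c$. Theorem \ref{thm:main} and the bound for triangle-free graphs give
$$\frac25-O(d^{-1/19})\leq c_d\leq\frac12.$$
We made no attempt to optimize the dependence on $d$. The exponent $2/5$ is the limit of our argument: a subset of $V$ on which $v$ is constant has $|V|^{3/5}$ elements, and no two of them lie in a common $k$-chain. In particular, we do not settle the conjecture in \cite{ST} that there is a $\delta>0$ such that all large Hasse diagrams have chromatic number at most $n^{1/2-\delta}$. We also leave the following question open.

\begin{problem}
Determine $\lim_{d\to\infty}c_d$. Is it smaller than $1/2$?
\end{problem}

\end{document}
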